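\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inv}{inv}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\F{{\mathbb{F}}}
\def\cO{{\mathcal{O}}}
\def\cC{{\mathcal{C}}}
\def\cE{{\mathcal{E}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cL{{\mathcal{L}}}
\def\cP{{\mathcal{P}}}
\def\cR{{\mathcal{R}}}
\def\cX{{\mathcal{X}}}

\begin{document}
\numberwithin{equation}{section}

\title[Elliptic curves of rank one, and root numbers]
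{Elliptic curves of rank one over $\Q$ and over a given number field, and root numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poonen asked whether, for a number field $L$, some elliptic curve over $\Q$ has rank one over both $\Q$ and $L$. Root numbers are expected to prevent this for certain $L$. We construct such curves for every $L$ that satisfies an explicit parity condition, which the Birch and Swinnerton-Dyer conjecture makes necessary for semistable curves. The condition holds, for example, for all solvable fields of odd degree. The rational point is supplied by the recently announced $2$-converse theorem.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Introduction}

In \cite{Po}, B.\,Poonen showed that $\Z$ is diophantine in the ring of integers of a number field $L$ if some elliptic curve $E$ over $\Q$ satisfies $\rank E(\Q)=\rank E(L)=1$, and he asked whether such a curve always exists. The expected answer depends on $L$. For instance, every elliptic curve over $\Q$ has root number $+1$ over $\Q(\sqrt{-1},\sqrt{17})$ (see \cite{Do}). We answer the question affirmatively whenever the root numbers of semistable curves leave room for it.

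Let $M$ be the normal closure of $L$ and let $G=\Gal(M/\Q)$. A complex representation of $G$ is \emph{orthogonal} if it preserves a non-degenerate symmetric bilinear form. Let $\cR(L)$ be the set of orthogonal irreducible constituents of the permutation representation $\C[\Hom(L,\C)]$. By a \emph{marked set} we mean a finite set $S$ of primes together with a character $\eta_\ell:G_{\Q_\ell}\to\{\pm1\}$, possibly trivial, for each $\ell\in S$. For a representation $\rho$ of $G$ we put
\[
\nu_S(\rho)=\sum_{\ell\in S}\dim H^0(\Q_\ell,\rho\otimes\eta_\ell).
\]

\begin{thm}\label{thm:main}
Let $L$ be a number field satisfying the following condition:
\begin{enumerate}
\item[$(\mathrm{P})$] there is a marked set $S$ such that $\nu_S(\mathbf{1})$ is odd and $\nu_S(\rho)$ is even for every non-trivial $\rho\in\cR(L)$.
\end{enumerate}
Then there are infinitely many elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that
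\[
E(L)=E(\Q)\simeq\Z
\]
and $\Sha(E/L)[2^\infty]$ is finite.
\end{thm}

Nothing else is assumed about the Galois group or the ramification of $L$. Under the Birch and Swinnerton-Dyer conjecture for Artin twists, (P) is necessary for the existence of a semistable curve of rank one over $\Q$ and $L$. If the decomposition groups of $M$ are cyclic, it is necessary for the existence of any such curve (Proposition \ref{prop:necessary}).

\begin{cor}\label{cor:main}
The conclusion of Theorem \ref{thm:main} holds in the following cases:
\begin{enumerate}[$(1)$]
\item $G$ is solvable and $[L:\Q]$ is odd;
\item $G$ acts doubly transitively on $\Hom(L,\C)$, and some prime has an odd number of primes of $L$ above it;
\item $L/\Q$ is abelian, and some prime has just one prime above it in the maximal multiquadratic subfield of $L$.
\end{enumerate}
\end{cor}

Theorem \ref{thm:main} comes from a result which prescribes a Selmer group as a Galois module. For an elliptic curve $E$ over $\Q$ we put
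\[
m(E,\rho)=\dim\bigl(H^1_f(M,V_2E)\otimes\rho\bigr)^G .
\]
For irreducible $\rho$ this is the multiplicity of $\rho$ in the $2^\infty$-Selmer group of $E/M$.

\begin{thm}\label{thm:Selmer}
Let $M/\Q$ be any finite Galois extension and $S$ any marked set. There are infinitely many elliptic curves $E$ over $\Q$, with distinct $j$-invariants, such that $E(M)$ is torsion-free and, for each irreducible representation $\rho$ of $\Gal(M/\Q)$,
\[
m(E,\rho)=\begin{cases}1&\text{if $\rho$ is orthogonal and $\nu_S(\rho)$ is odd},\\ 0&\text{otherwise}.\end{cases}
\]
\end{thm}

Earlier work on rank stability mostly concerns cyclic extensions of prime degree, which suffice for Hilbert's tenth problem. B.\,Mazur and K.\,Rubin \cite{Ma--Ru} treated these assuming the finiteness of Tate--Shafarevich groups. Unconditional results for quadratic extensions were obtained by P.\,Koymans and C.\,Pagano \cite{Ko--Pa}, by L.\,Alp\"oge, M.\,Bhargava, W.\,Ho and A.\,Shnidman \cite{ABHS} with abelian varieties, and by D.\,Zywina \cite{Zy} with elliptic curves of rank one. Special families of fields are studied in \cite{Ga--Pa} and \cite{KLS}, and rational twists over multiquadratic fields in \cite{Sim}. The closest work to Theorem \ref{thm:Selmer} is that of A.\,Smith \cite{Sm}, who determines the distribution of $2^\infty$-Selmer coranks in twist families under hypotheses on the residual representation and its submodules. We prove only an existence statement, but we allow an arbitrary Artin representation, and we also determine the parities.

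\begin{rem}\label{rem:scope}
(1) To pass from Theorem \ref{thm:Selmer} to Theorem \ref{thm:main} we use the $2$-converse theorem of the preprint \cite{OAI}: \emph{if the $2^\infty$-Selmer group of an elliptic curve $E$ over $\Q$ has corank one, then $\rank E(\Q)=1$.} Theorem \ref{thm:Selmer} does not depend on it.

(2) We do not decide Poonen's question for all $L$. If (P) fails, a curve that is supercuspidal at a prime with non-cyclic decomposition group might still have the right root numbers, and our method does not reach such curves. Nor do we construct curves of stable rank at least two.
\end{rem}

We describe the proof of Theorem \ref{thm:Selmer}. It uses curves for which $\Q(E[2])$ is a cyclic cubic field. Then $E[2]$ is irreducible over $\F_2$ but reducible over $\F_4$, and both facts are needed.

\textbf{Step 1.} The parity of $m(E,\rho)$ (Proposition \ref{prop:parity}).

The residual representation of an orthogonal twist of $E$ is a sum of two modules in Cartier duality. This expresses the parity of $m(E,\rho)$ by local terms. Computing a parity from a reducible residual representation goes back to J.\,Cassels \cite{Cas} (see also \cite{CFKS}), and the quadratic spaces that we use are modelled on \cite{Po--Ra} and \cite{KMR}.

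\textbf{Step 2.} The choice of a first curve (Proposition \ref{prop:initial}).

We find a curve with the local behaviour required in Step 1, whose $2$-Selmer group over $M$ contains no $\F_4$-line.

\textbf{Step 3.} Lowering the corank (Theorem \ref{thm:lower}).

We show that a quadratic twist lowers the corank over $M$ as long as the Selmer representation carries an invariant alternating form. Following Smith \cite{Sm}, we compare the twists at the vertices of a cube and select the last primes by their Frobenius elements. We regard the Selmer groups as values of a measure on a horizontal group of characters, as D.\,Kriz and A.\,Nordentoft \cite{Kr--No} do for $L$-values. A difficulty is that an alternating form is symmetric modulo $2$, so that the obvious Frobenius symbol vanishes identically. We overcome it by giving one edge of the cube order four and using the duality of A.\,Morgan and A.\,Smith \cite{Mo--Sm} (Lemma \ref{lem:key}).

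Steps 1, 2 and 3 occupy \S\ref{sec:parity}, \S\ref{sec:initial} and \S\ref{sec:lower}. The two theorems are proved in \S\ref{sec:proof}. In \S\ref{sec:examples} we compare (P) with root numbers and prove Corollary \ref{cor:main}.

\subsection{Notation}

We fix an isomorphism $\overline{\Q}_2\simeq\C$. The absolute Galois group of a field $F$ is $G_F$, and $G_\Sigma$ is the Galois group of the maximal extension of $\Q$ unramified outside a set $\Sigma$ of places. We write $c_\infty\in G$ for a complex conjugation, $w(E)$ for the root number of $E$, $E^\chi$ for its twist by a quadratic character $\chi$, and $\bar\chi$ for $\chi$ regarded as a homomorphism to $\F_2$. For a lattice $T\subset V$, the group $H^1_f(\,\cdot\,,T)$ is the preimage of the Bloch--Kato subspace $H^1_f(\,\cdot\,,V)$. For local and global duality, Euler characteristics and the Greenberg--Wiles formula we refer to \cite[Chapters VII, VIII]{NSW}.

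\section{The parity of the multiplicities}\label{sec:parity}

In \S\ref{sec:parity}--\S\ref{sec:lower} we fix a finite Galois extension $M/\Q$ with group $G$ and a marked set $S$.

\subsection{Even lattices}

Let $K$ be a sufficiently large number field containing $\mu_3$, let $\mathfrak{p}$ be a prime of $K$ above $2$, and let $\cO$, $\varpi$, $\kappa$ be the valuation ring, a uniformizer and the residue field of $K_{\mathfrak p}$. An \emph{even lattice} is a free $\cO$-module $\Lambda$ of finite rank with an action of $G$ and an invariant quadratic form $q:\Lambda\to\cO$ whose polar form is perfect. Its rank is even.

\begin{lem}\label{lem:even}
Let $\rho$ be an orthogonal irreducible representation of $G$, and let $j\in\{3,4\}$ be such that $\dim\rho+1+j$ is even. If $K$ is large, then $\mathbf{1}\oplus\det\rho$ and $\rho\oplus\det\rho\oplus\mathbf{1}^{\oplus j}$ contain even lattices.
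\end{lem}
\begin{proof}
For the first, let $G$ permute the coordinates of $(\cO^2,xy)$ through $\det\rho$. The second maps $G$ into a split even special orthogonal group. A bounded subgroup of a split semisimple group over a local field becomes conjugate to a group of integral points after a finite extension (\cite[Proposition 8]{Se}, \cite[Lemma 2.4]{La}). These points preserve the lattice with the form $\sum x_iy_i$.
\end{proof}

We fix such lattices for all $\rho$. For an even lattice $\Lambda$ and an elliptic curve $E$ over $\Q$, we put $N=\Lambda/\varpi$ and $W=E[2]\otimes N$, and we identify $W$ with the $\varpi$-torsion of $E[2^\infty]\otimes\Lambda$. Let $\cF_v\subset H^1(\Q_v,W)$ be the image of $H^1_f(\Q_v,T_2E\otimes\Lambda)$. It is its own annihilator for the cup product, and it contains the kernel of $H^1(\Q_v,W)\to H^1(\Q_v,E[2^\infty]\otimes\Lambda)$. Let $\Sel_{\cF}(W)$ be the Selmer group defined by these conditions.

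\begin{lem}\label{lem:alternating}
If $E(M)[2]=0$, then $\dim_\kappa\Sel_{\cF}(W)\equiv m(E,\Lambda[1/2])\pmod 2$.
\end{lem}
\begin{proof}
For large $K$, the lattice $\Lambda$ is the completion of a $G$-stable $\cO_K$-lattice $\Lambda'$ on which $q$ is $\cO_K$-valued. Let $A$ be the abelian variety $E\otimes\Lambda'$ of \cite{MRS}. Since $H^0(\Q,W)=0$, we have $\Sel_{\cF}(W)=\Sel_{\mathfrak p^\infty}(A)[\varpi]$. So it suffices to show that $\dim_\kappa Y[\varpi]$ is even, where $Y$ is the quotient of $\Sha(A)[\mathfrak p^\infty]$ by its divisible part.

Pulling back the Poincar\'e bundle of $E\times E$ defines a symmetric, bilinear and Galois-equivariant map $\Hom(\Lambda',\Z)^2\to\mathrm{Pic}(A_{\overline{\Q}})$. Hence each invariant $\Z$-valued quadratic form on $\Lambda'$ gives a line bundle on $A$ over $\Q$, whose associated map $A\to A^\vee$ is the one induced by the polar form. We apply this to $\mathrm{Tr}_{K/\Q}(tq)$, for $t$ in the inverse different, and call the resulting map $\lambda_t$. By Tate's theorem (\cite[Theorem 3.3]{Ta}; see also \cite{Po--St}), the Cassels--Tate pairing satisfies $\langle y,\lambda_ty\rangle=0$. If $t$ generates the inverse different at $\mathfrak p$, then $(y,y')=\langle y,\lambda_ty'\rangle$ is a perfect $\cO$-balanced pairing on $Y$, and $(y,uy)=0$ for all $u\in\cO$. It is therefore the trace of a perfect alternating $\cO$-bilinear pairing, and $Y$ is the square of an $\cO$-module.
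\end{proof}

\subsection{A class of elliptic curves}

We fix an ordinary elliptic curve over $\F_2$ and write $\alpha$ for the character of $G_{\Q_2}$ on its $2$-adic Tate module. Let $(\ell,\theta)$ be $(2,\alpha)$, or $(\ell,\eta_\ell)$ with $\ell\in S$. We choose $n_0\ge1$ so that, for each such pair and each of our finitely many even lattices,
\begin{equation}\label{eq:B}
B_\theta=\ker\bigl(H^1(\Q_\ell,N)\to H^1(\Q_\ell,\Lambda(\theta)\otimes\Q_2/\Z_2)\bigr)
\end{equation}
already maps to zero in $H^1(\Q_\ell,\Lambda(\theta)\otimes2^{-n_0}\Z/\Z)$.

Let $\cC(S)$ be the set of elliptic curves $E$ over $\Q$ with square discriminant and $E(M)[2]=0$ such that each prime $\ell$ satisfies one of the following conditions:
\begin{enumerate}[(a)]
\item $\ell\in S$, and $E_{\Q_\ell}$ is the twist by $\eta_\ell$ of a Tate curve whose parameter is a $2^{n_0}$-th power;
\item $\ell=2\notin S$, the reduction of $E$ is the fixed ordinary curve, and the connected part of $E[2^{n_0}]$ has a $G_{\Q_2}$-stable complement;
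\item $\ell\notin S$ is odd, $E(\Q_\ell)[2]=0$, and a quadratic twist of $E$ has good reduction at $\ell$;
\item $\ell\notin S$ is odd and unramified in $M$, and at $\ell$ either $E$ has good reduction or $E[2]$ is ramified;
\item $\ell\notin S$ splits completely in $M$.
\end{enumerate}
For $E\in\cC(S)$ the field $\Q(E[2])$ is cyclic cubic and is not contained in $M$. We regard $E[2]$ as a line over $\F_4=\F_2(\zeta)$ on which $G_\Q$ acts by scalars.

\subsection{The parity formula}

\begin{prop}\label{prop:parity}
Let $E\in\cC(S)$ and put $\delta(\rho)=m(E,\rho)+\nu_S(\rho)+\dim\rho^{c_\infty}$. For every orthogonal irreducible $\rho$ we have $\delta(\rho)\equiv\delta(\mathbf 1)\dim\rho\pmod2$.
\end{prop}
\begin{proof}
The function $\delta$ is additive. By Lemma \ref{lem:even} it suffices to show that $\delta(\rho)$ is even when $\rho=\Lambda[1/2]$ for one of the fixed even lattices.

The two eigenlines of $E[2]\otimes\kappa$ give a decomposition $W=W^+\oplus W^-$ into Cartier dual modules. Let $\Sigma$ consist of $\infty$, $2$, and the primes that are bad for $E$ or ramified in $M$. On $H^1(\Q_v,W)$ the function $Q_v(x)=\inv_v(x^+\cup x^-)$ is a $\kappa$-valued quadratic form whose polar form is the cup product. By a Lagrangian we mean a subspace of half dimension on which the form vanishes. Recall that the Lagrangians fall into two families, and that $U$, $U'$ lie in the same family exactly when $\dim U/(U\cap U')$ is even. The subspace $\cF_v'=H^1(\Q_v,W^+)$ is Lagrangian. By Poitou--Tate duality and reciprocity, so is the image of $H^1(G_\Sigma,W)$ in $\bigoplus_{v\in\Sigma}H^1(\Q_v,W)$. We check below that $\cF_v$ is Lagrangian too. It follows that
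\[
\dim\Sel_{\cF}(W)\equiv\dim\Sel_{\cF'}(W)+\sum_{v\in\Sigma}\dim\cF_v'/(\cF_v\cap\cF_v')\pmod 2.
\]
Now $\Sel_{\cF'}(W)$ is the direct sum of $H^1(G_\Sigma,W^+)$ and its dual Selmer group. As $H^0(\Q,W)=0$, the Greenberg--Wiles formula shows that its dimension is congruent to $\sum_v(\dim\cF'_v-\dim H^0(\Q_v,W^+))$. With Lemma \ref{lem:alternating} we obtain
\[
m(E,\rho)\equiv\sum_{v\in\Sigma}t_v\pmod2,\qquad t_v=\dim H^0(\Q_v,W^+)-\dim(\cF_v\cap\cF_v').
\]

We compute the $t_v$. For a cocycle $x$ with values in $N$, the cocycle $x\cup x$ is the coboundary of $q\circ x$. So the cup product on $H^1(\Q_v,N)$ is alternating, and this space has even dimension.

\emph{Cases} (a), (b) \emph{and $v=\infty$.} Here $G_{\Q_v}$ acts trivially on $E[2]$, and there is an exact sequence $0\to\Z_2(\theta^{-1})(1)\to T_2E\to\Z_2(\theta)\to0$ which splits modulo $2^{n_0}$. The character $\theta$ is $\eta_v$, $\alpha$ and $\mathbf 1$ respectively. Let $e_0,e_1\in E[2]$ be the points belonging to the submodule and to its complement. Define $B=B_\theta$ by (\ref{eq:B}). By the choice of $n_0$ (at $\infty$, because the sequence splits), $e_1\otimes B\subset\cF_v$. By local duality $B^\perp$ is the image of $H^1(\Q_v,\Lambda(\theta^{-1})(1))$. This group maps into $H^1_f(\Q_v,T_2E\otimes\Lambda)$: for $v=2$ by Kummer theory for the Tate curve or the formal group, and for $v\ne2$ because $H^1(\Q_v,V_2E\otimes\rho)=0$. Comparing dimensions, we get
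\[
\cF_v=(e_0\otimes B^\perp)\oplus(e_1\otimes B).
\]
For $x\in B^\perp$ and $y\in B$, the value $Q_v(e_0\otimes x+e_1\otimes y)$ is a linear combination of $x\cup x$, $x\cup y$ and $y\cup y$, so $\cF_v$ is Lagrangian. The Lagrangian $e_1\otimes H^1(\Q_v,N)$ has even dimension and meets $\cF_v'$ trivially, so these two lie in the same family. Hence $\dim(\cF_v\cap\cF_v')\equiv\dim B$. Finally $B\simeq H^0(\Q_v,\Lambda(\theta)\otimes\Q_2/\Z_2)/\varpi$, which gives
\[
t_v\equiv\dim H^0(\Q_v,N)-\dim B=\dim H^0(\Q_v,\rho\otimes\theta).
\]
In case (b) this is zero, since $\alpha$ has infinite order.

\emph{Case} (c). The image of $G_{\Q_v}$ on $T_2E$ is abelian and has order $3$ modulo $2$. So $T_2E\otimes\cO$ is the sum of two characters $\theta^\pm$ of infinite order which lift the eigenlines. As $H^1(\Q_v,V_2E\otimes\rho)=0$, the space $\cF_v$ is the direct sum of the kernels of $H^1(\Q_v,W^\pm)\to H^1(\Q_v,\Lambda(\theta^\pm)\otimes\Q_2/\Z_2)$. It is therefore Lagrangian, and $t_v=\dim H^0(\Q_v,\rho\otimes\theta^+)=0$ as above.

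\emph{Case} (d). Since $v\in\Sigma$, the module $E[2]$ is ramified while $N$ is not. All the local cohomology of $W$ vanishes.

\emph{Case} (e). Here $\cF_v=(E(\Q_v)/2)\otimes N$, and $G_{\Q_v}$ acts trivially on $N$. The form on $N$ is alternating, so $Q_v(\sum x_i\otimes n_i)=\sum_{i<j}\langle n_i,n_j\rangle\inv_v(x_i\cup x_j)$, and this vanishes for $x_i\in E(\Q_v)/2$. Both terms of $t_v$ are multiples of the even number $\dim N$.

Adding up, we find $m(E,\rho)\equiv\nu_S(\rho)+\dim\rho^{c_\infty}$.
\end{proof}

\section{The first curve}\label{sec:initial}

For $E\in\cC(S)$, let $\Sigma(E)$ consist of $\infty$, $2$, and the primes that are bad for $E$ or ramified in $M$. A quadratic character $\chi$ is \emph{admissible} for $E$ if it is trivial on $G_{\Q_v}$ for all $v\in\Sigma(E)$ and ramifies only at primes that split completely in $M$. Then $E^\chi\in\cC(S)$ and $w(E^\chi)=w(E)$. The group $H^1(M,E[2])$ is an $\F_4$-vector space, and we put
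\[
Z(E)=\{x\in\Sel_2(E/M)\mid\zeta x\in\Sel_2(E/M)\}.
\]

\begin{prop}\label{prop:initial}
Let $\epsilon=\pm1$, and let $\ell_0,\ell_1,\ell_2\ge5$ be distinct primes outside $S$ that split completely in $M$. There is $E\in\cC(S)$ with $w(E)=\epsilon$ and $Z(E)=0$, which has multiplicative reduction at $\ell_0$ and Kodaira type $\mathrm{I}_0^*$ at $\ell_1$ and $\ell_2$.
\end{prop}
\begin{proof}
We first ignore the condition $Z(E)=0$. Let $\Sigma_0$ consist of $S$, $2$, $3$, $\ell_0$, $\ell_1$, $\ell_2$ and the primes ramified in $M$. For $\ell\in\Sigma_0$ we choose a curve over $\Q_\ell$ with $j\ne0,1728$ as follows. For $\ell\in S$ we take a curve as in (a). For $\ell=2\notin S$ we take the canonical lift of the fixed ordinary curve. For $\ell_0$ we take the Tate curve with parameter $\ell_0^2$. For the other $\ell$ we take $y^2=f(x)$ with $f$ irreducible modulo $\ell$, twisted by a ramified quadratic character if $\ell=\ell_1,\ell_2$. All these curves have square discriminant, and the properties that we use persist for nearby curves.

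Consider the twists
\[
E_{t,d}:\ dy^2=x^3+tx^2-(t+3)x+1
\]
of the curves of \cite{Wa}. They have square discriminant and $j=1728+(16t+24)^2$. Since $j-1728=c_6^2/\Delta$, each of the local curves has this form. We choose $t\in\Q$, integral outside $\Sigma_0$ and close to the local parameters. At $\ell\notin\Sigma_0$ the reduction of $E_{t,1}$ is potentially good and the discriminant has even valuation, so inertia acts on the Tate module through a group of order $1$, $2$, $3$ or $6$. Let $D$ be the product of the primes where this order is $2$. We take $d=Dd_0p$, where $d_0$ is supported on $\Sigma_0$ and $p$ is a new prime inert in the cubic field, so that $d$ lies in the prescribed square classes at $\Sigma_0$. This is possible because quadratic conditions on $p$ are independent of the cubic field. Then $E=E_{t,d}$ satisfies (c) at $p$ and (d) at the other primes outside $\Sigma_0$. The condition at $\ell_1$ gives $E(M)[2]=0$, so $E\in\cC(S)$. If $w(E)\neq\epsilon$, we twist by $-p'$, where $p'$ is a new prime inert in the cubic field and $-p'$ is a square at all finite places of $\Sigma(E)$. This changes the root number and preserves $\cC(S)$.

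Suppose now that $0\ne z\in Z(E)$. We shall find an admissible twist with smaller $Z$, which proves the proposition by induction. An element $g\in G_{M(E[2])}$ acts on $E[4]$ as $1+2A(g)$, with $A(g)\in\mathrm{End}_{\F_2}(E[2])$. The map $A'(g)=A(g)\zeta-\zeta A(g)$ is $\F_4$-antilinear, so it is zero or invertible. The homomorphism $A'$ is non-zero, since $A$ takes a non-zero nilpotent value on inertia at $\ell_0$. The restriction of $z$ to $G_{M(E[2])}$ is also non-zero. Let $F$ be obtained from $M(E[2])$ by adjoining $\mu_8$ and the square roots of the primes in $\Sigma(E)$. The group $\Gal(M(E[2])/M)$ of order $3$ acts trivially on $\Gal(F/M(E[2]))$, and it has no non-zero fixed vector in the targets of $A'$ and $z$. So both homomorphisms are non-zero on $G_F$, and some $g\in G_F$ has $A'(g)\ne0$ and $z(g)\ne0$.

Let $\ell$ be a new prime with Frobenius $g$ in a sufficiently large finite extension. The character $\chi$ of $\Q(\sqrt\ell)$ is admissible, and the $2$-Selmer conditions of $E$ and $E^\chi$ over $M$ differ only above $\ell$. At such a place the condition for $E^\chi$ consists of the Kummer classes of the points $P\in E[2]$, that is, of the homomorphisms $\sigma\mapsto(\bar\chi(\sigma)+A(\sigma))P$. Here $P$ is the value on a generator of tame inertia. If $\zeta$ times this class also satisfies the condition, then $A'(g)P=0$, so $P=0$. Hence $Z(E^\chi)$ consists of classes of $Z(E)$ that are trivial above $\ell$, and it does not contain $z$.
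\end{proof}

\section{Lowering the corank}\label{sec:lower}

This section is devoted to the following theorem.

\begin{thm}\label{thm:lower}
Let $E\in\cC(S)$ satisfy $Z(E)=0$, and suppose that $\bigwedge^2H^1_f(M,V_2E)$ has a non-zero $G$-invariant. Then there is an admissible $\chi$ such that $Z(E^\chi)=0$ and
\[
\dim H^1_f(M,V_2E^\chi)<\dim H^1_f(M,V_2E).
\]
\end{thm}

\subsection{A matrix for all twists}

We put $\Sigma=\Sigma(E)$ and $\cL=H^1_f(M,T_2E)$. Since $E(M)[2]=0$, this is a $\Z_2[G]$-lattice, $\cL/2$ embeds in $\Sel_2(E/M)$, and $H^1_f(\Q,T_2E\otimes\Lambda)=(\cL\otimes\Lambda)^G$ for every $\Z_2[G]$-lattice $\Lambda$. Let $\Lambda_0=\Hom(\cL,\Z_2)$, let $\Lambda_1,\Lambda_2,\dots$ be lattices in the finitely many irreducible $\Q_2[G]$-modules, and put
\[
\Lambda=\textstyle\bigoplus_{i\ge0}\Lambda_i,\qquad T=T_2E\otimes\Lambda .
\]
Let $s\in H^1_f(\Q,T_2E\otimes\Lambda_0)$ correspond to the identity of $\cL$. By hypothesis $\Lambda_0$ has an invariant alternating form $\Psi$ that is non-zero modulo $2$. We extend $\Psi$ by zero to $\Lambda$. Its product with the Weil pairing is a \emph{symmetric} pairing $b:T\times T\to\Z_2(1)$.

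Let $\cP$ be the set of primes outside $\Sigma$ that split completely in $M$ and are inert in $\Q(E[2])$. Let $\cX$ be the group of characters $G_\Q\to\mu_4$ that are unramified outside $\cP$ and trivial on $G_{\Q_v}$ for $v\in\Sigma$. Taking ratios of quartic characters of prime conductor, we see that $\cX$ contains $(\Z/4)^r$ for every $r$. We put $\cG=\Hom(\cX,\mu_4)$, which is a quotient of $G_\Q$. For a finite subgroup $X\subset\cX$ we put $R_X=\Z_2[\Hom(X,\mu_4)]$, so that $\Z_2[[\cG]]=\varprojlim R_X$.

Let $U$ be a finite module over some $R_X$, and let $G_\Q$ act diagonally on $T\otimes U$. At $\ell\in\cP$ every composition factor of $T\otimes U$ is $E[2]$, with Frobenius of order $3$. Hence
\begin{equation}\label{eq:acyclic}
H^i(\Q_\ell,T\otimes U)=0\qquad(\ell\in\cP,\ i\ge0).
\end{equation}
In particular a quadratic $\chi\in\cX$ is admissible and has $\Sel_2(E^\chi/M)=\Sel_2(E/M)$, so $Z(E^\chi)=0$. For $v\in\Sigma$ the action of $G_{\Q_v}$ on $U$ is trivial, and we let $\cF_v(U)$ be the image of $H^1_f(\Q_v,T)\otimes U$ in $H^1(\Q_v,T\otimes U)$. Let $\Sel(U)$ be the group of classes in $H^1(\Q,T\otimes U)$ that are unramified outside $\Sigma$ and lie in $\cF_v(U)$ for $v\in\Sigma$.

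The functor $\cF_v$ preserves surjections. For $U'\subset U$, the group $\cF_v(U')$ is the preimage of $\cF_v(U)$. Indeed, for any embedding of groups $U\to(\Q_2/\Z_2)^r$, the group $\cF_v(U)$ is the preimage of $H^1_f(\Q_v,T\otimes\Q_2/\Z_2)^r$, as one sees by reducing to cyclic $U$.

\begin{lem}\label{lem:matrix}
There is a matrix $\Phi$ over $\Z_2[[\cG]]$, of some size $r\times r'$, such that
\[
\Sel(U)\simeq\{u\in U^r\mid u\Phi=0\}
\]
functorially in $U$. It may be taken block diagonal with respect to the $\Lambda_i$.
\end{lem}
\begin{proof}
We may treat each $\Lambda_i$ separately. Since $H^0(\Q,T\otimes U)=0$, the functor $\Sel$ is left exact. We extend it to unions of finite modules. Let $I$ be the Pontryagin dual of $R_X$, and let $Y_X$ be the Pontryagin dual of $\Sel(I)$. A copresentation $0\to U\to I^i\to I^j$ gives $\Sel(U)=\Hom_{R_X}(Y_X,U)$. Hence $Y_X$ has $r=\dim\Sel(\F_2)$ generators, and $Y_{X'}\otimes_{R_{X'}}R_X=Y_X$ for $X\subset X'$. We choose the generators compatibly.

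The minimal number of relations is the dimension of $\Ext^1_{R_X}(Y_X,\F_2)$, which is the cokernel of $\Sel(I)\to\Sel(I/\F_2)$. Let $\Sigma'$ be the union of $\Sigma$ and the primes ramified in $X$. A class lifts unless it meets a global obstruction in $H^2(G_{\Sigma'},T/2)$, or a local one in a subquotient of $\bigoplus_{v\in\Sigma}H^1(\Q_v,T/2)$. By (\ref{eq:acyclic}) we have $H^1(G_{\Sigma'},T/2)=H^1(G_\Sigma,T/2)$, so the Euler characteristic formula bounds $H^2(G_{\Sigma'},T/2)$ independently of $X$. Thus a fixed number $r'$ of relations suffices. The $r'$-tuples that generate the relations of $Y_X$ form an inverse system of non-empty compact sets, and any element of the limit gives $\Phi$.
\end{proof}

For quadratic or trivial $\chi\in\cX$, the left kernel of $\Phi(\chi)$ is $H^1_f(\Q,T\otimes\chi)$. In particular $s$ is a vector with $s\Phi(\mathbf 1)=0$. We choose $c\ge0$ so that all non-zero elementary divisors of $\Phi(\mathbf 1)$ divide $2^c$, and we put
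\[
a=c+3,\qquad k=a+c+1,\qquad e=2k+a .
\]
For Theorem \ref{thm:lower} it suffices to find a quadratic $\chi\in\cX$ with
\begin{equation}\label{eq:goal}
\Phi(\chi)\equiv\Phi(\mathbf 1)\pmod{2^{c+1}},\qquad\rank\Phi(\chi)>\rank\Phi(\mathbf 1).
\end{equation}
Indeed, the congruence shows that no block loses rank, so no multiplicity $m(E,\rho)$ increases. The inequality then shows that some multiplicity decreases.

\subsection{Congruences between values of measures}

\begin{lem}\label{lem:density}
There is a constant $D$, depending only on $e$, with the following property. Let $X\subset\cX$ be a finite subgroup and let $f_1,\dots,f_t\in\Z_2[\mu_4][[\cG]]$. Then at least $2^{-Dt}|X|$ elements $\chi\in X$ satisfy $f_j(\chi)\equiv f_j(\mathbf 1)\pmod{2^e}$ for all $j$.
\end{lem}
\begin{proof}
This is an argument of Chevalley--Warning type. We write $X$ as a product of cyclic groups, with dual generators $\sigma_i$, and identify it as a set with $\{0,1\}^h$, using at most two coordinates for each factor. Expand $f_j$ in the elements $\sigma_i-1$. A product of $2e$ of them is divisible by $2^e$ at every $\chi$. So, modulo $2^e$, each of the two coordinates of $f_j(\chi)-f_j(\mathbf 1)\in\Z_2[\mu_4]$ is an integer polynomial $P$ of degree at most $4e$ on $\{0,1\}^h$. The integer $\binom{P-1}{2^e-1}$ is odd exactly when $2^e\mid P$. As an integer-valued function on $\{0,1\}^h$, it is a multilinear polynomial with integer coefficients, of degree at most $4e2^e$. Thus the set in question is the support of a polynomial over $\F_2$ of degree at most $8e2^et$, and it contains $\mathbf 1$. A non-zero polynomial function of degree $d$ on $\F_2^h$ is non-zero at $2^{h-d}$ points or more.
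\end{proof}

\begin{lem}\label{lem:subgroup}
For every $h$ there is a subgroup $X_0\simeq(\Z/4)^h$ of $\cX$ such that $\Phi(\psi)\equiv\Phi(\mathbf 1)\pmod{2^e}$ for all $\psi\in X_0$.
\end{lem}
\begin{proof}
Let $X_0$ be given, and take $X\simeq(\Z/4)^{h'}$. By Lemma \ref{lem:density}, the proportion of $\chi\in X$ with $\Phi(\psi\chi)\equiv\Phi(\psi)\pmod{2^e}$ for all $\psi\in X_0$ is bounded below independently of $h'$. The proportion with $\chi^2\in X_0$ tends to $0$ as $h'$ grows. So we can enlarge $X_0$ by a factor $\Z/4$.
\end{proof}

\subsection{The Cassels--Tate pairing}\label{subsec:CT}

We recall the results of \cite{Mo--Sm} that we need. Let $\cE:0\to W_1\to W\to W_2\to0$ be an exact sequence of finite $G_\Q$-modules. Suppose that $W$ has local conditions, unramified almost everywhere, and give $W_1$ their preimages and $W_2$ their images. Cartier duals carry the orthogonal conditions. There is a pairing
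\[
[\ ,\ ]_{\cE}:\Sel W_2\times\Sel W_1^\vee\to\Q/\Z
\]
whose left kernel is the image of $\Sel W$. It is natural for morphisms of such sequences, and $[x,y]_{\cE}=[y,x]_{\cE^\vee}$. To compute it, lift the cocycle $x$ to a cochain $f$ with values in $W$, and choose a $2$-cochain $\varepsilon$ with values in $\overline{\Q}^\times$ such that $d\varepsilon=df\cup y$. For each $v$, lift $x|_{G_{\Q_v}}$ to a cocycle $f_v$ satisfying the local condition. Then
\begin{equation}\label{eq:CT}
[x,y]_{\cE}=\sum_v\inv_v\bigl((f-f_v)\cup y-\varepsilon\bigr).
\end{equation}

We apply this to $T$ tensored with sequences of modules $U$, and we omit $T$ from the notation. On a group ring we use the invariant symmetric pairing for which the group elements are orthonormal. Its product with $b$ is again denoted by $b$. Through $b$, a Selmer class for a quotient $R/J^\perp$ of a group ring $R$ defines a Selmer class for $(T\otimes J)^\vee$.

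Let $\psi_1,\dots,\psi_{k-1}\in\cX$, where $\psi_i^2=\mathbf 1$ for $i\ge2$, and suppose that $\Phi\equiv\Phi(\mathbf 1)\pmod{2^e}$ on the group they generate. They define a homomorphism from $\cG$ to $\Delta_0=\Z/4\times(\Z/2)^{k-2}$, whose standard generators we call $\sigma_1,\dots,\sigma_{k-1}$. We put $R_0=\F_2[\Delta_0]$. By Fourier inversion the image of $\Phi$ over $R_0$ is the constant matrix $\Phi(\mathbf 1)$. So the constant vector $s$ defines a class $x\in\Sel(R_0)$, which maps to $s\bmod2$ under the augmentation. For $\chi\in\cX[2]$, let $\cG$ act on $\F_2[\sigma_k]/(\sigma_k^2-1)$ through $\chi$, and consider
\[
\cE_\chi:\ 0\to R_0\xrightarrow{\ \sigma_k-1\ }R_0[\sigma_k]/(\sigma_k^2-1)\to R_0\to0 .
\]
We define
\[
\beta(\chi)=[x,\sigma_1x]_{\cE_\chi}\in\tfrac12\Z/\Z\simeq\F_2 .
\]

\begin{lem}\label{lem:key}
Let $\psi_k\in\cX[2]$. Suppose that $\beta(\psi_k)\ne0$, and that
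\[
\Phi(\psi_1^{j_1}\cdots\psi_k^{j_k})\equiv\Phi(\mathbf 1)\pmod{2^e}\qquad\text{whenever some $j_i$ is $0$.}
\]
Then $\chi=\psi_1^2\psi_2\cdots\psi_k$ satisfies $(\ref{eq:goal})$.
\end{lem}
\begin{proof}
We put $\Delta=\Delta_0\times\langle\sigma_k\rangle$ and $\xi=\prod_{i\ge2}(\sigma_i-1)$. Expand the image of $\Phi$ over $\Z_2[\Delta]$ in the products $\prod_{i\in I}(\sigma_i-1)$ for $I\subset\{2,\dots,k\}$, with coefficients in $\Z_2[\sigma_1]$. The coefficient of a proper subset $I$ is obtained from the values of $\Phi$ at characters with some $j_i=0$, with denominators dividing $2^k$. The same holds for the remaining coefficient evaluated at $\sigma_1=1$. Hence
\begin{equation}\label{eq:expansion}
\Phi\equiv\Phi(\mathbf 1)+\xi\,C(\sigma_1)\pmod{2^{k+a}},\qquad C(1)\equiv0\pmod{2^{k+a}},
\end{equation}
for a matrix $C$ over $\Z_2[\sigma_1]$. In particular $\Phi(\chi)=\Phi(\mathbf 1)+2^{k-1}C'$ with $C'\equiv\pm C(-1)\pmod{2^a}$. This gives the congruence in (\ref{eq:goal}), and $\rank\Phi(\chi)\ge\rank\Phi(\mathbf 1)$.

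Assume that the ranks are equal. We choose bases in which $\Phi(\mathbf 1)=\left(\begin{smallmatrix}H&0\\0&0\end{smallmatrix}\right)$, with $2^cH^{-1}$ integral. Then
\[
C'_{22}=2^{k-1}C'_{21}(H+2^{k-1}C'_{11})^{-1}C'_{12}\equiv0\pmod{2^a}.
\]
As $s$ is supported on the second block of rows, there is a vector $s'$ with
\begin{equation}\label{eq:sprime}
2^cs\,C(-1)+s'\Phi(\mathbf 1)\equiv0\pmod{2^a}.
\end{equation}

Let $R=(\Z/2^a)[\Delta]$ and $J=\xi R$. We have $\xi^2=(-2)^{k-1}\xi=0$ in $R$, so $J\subset J^\perp$. Consider the sequence $\cE:0\to J\to R\to R/J\to0$. By (\ref{eq:expansion}) the constant vector $s$ lies in $\Sel(R/J)$. For $u\in R$ we put $\gamma(u)=[s,us]_{\cE}$. The pairing $b$ is a symmetric morphism $\cE\to\cE^\vee$, so duality and naturality show that $[\ ,\ ]_{\cE}$ is symmetric on $\Sel(R/J)$. It is also $\Delta$-invariant. Therefore
\begin{equation}\label{eq:symmetry}
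\gamma(\sigma_1)=\gamma(\sigma_1^{-1}).
\end{equation}
Let $\cE_\pm$ be the quotient of $\cE$ obtained by setting $\sigma_1=\pm1$. The dual of the quotient map is multiplication by $u_\pm=\sum_{j=0}^3(\pm\sigma_1)^j$, so $\gamma(u_\pm)=[s,s]_{\cE_\pm}$. By (\ref{eq:expansion}) the class $s$ lifts to the middle term of $\cE_+$. By (\ref{eq:sprime}) the class $2^cs$ lifts to $2^cs+\xi s'$ in the middle term of $\cE_-$. Hence $\gamma(u_+)=0$ and $2^c\gamma(u_-)=0$. Since $u_+-u_-=2(\sigma_1+\sigma_1^{-1})$, the symmetry (\ref{eq:symmetry}) yields
\[
2^{a-1}\gamma(\sigma_1)=2^c\gamma(u_+-u_-)=0 .
\]

On the other hand, let $\bar\cE$ be the reduction of $\cE$ modulo $2$. Naturality for $2^{a-1}:\bar\cE\to\cE$ gives $2^{a-1}\gamma(\sigma_1)=[s,\sigma_1s]_{\bar\cE}$. The identity of the middle term is a morphism $\bar\cE\to\cE_{\psi_k}$ which sends $s$ to $x$. So $[s,\sigma_1s]_{\bar\cE}=\beta(\psi_k)\ne0$, a contradiction.
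\end{proof}

\subsection{Variation with Frobenius elements}

Let $n\ge1$. By Lemma \ref{lem:subgroup} there are independent characters $\psi_{i,j}\in\cX$ for $1\le i\le k-1$ and $1\le j\le n$, of order $4$ for $i=1$ and of order $2$ for $i\ge2$, such that $\Phi\equiv\Phi(\mathbf 1)\pmod{2^e}$ on the group they generate. Each $\tau\in\mathcal T=\{1,\dots,n\}^{k-1}$ gives a tuple $(\psi_{i,\tau_i})_i$, and hence a class $x_\tau$ and a function $\beta_\tau$ as in \S\ref{subsec:CT}.

\begin{lem}\label{lem:Frobenius}
The map $(\beta_\tau)_\tau:\cX[2]\to\F_2^{\mathcal T}$ is a surjective homomorphism.
\end{lem}
\begin{proof}
We first give a formula for $\beta=\beta_\tau$. Fix a cocycle $x=x_\tau$ and put $y=\sigma_1x$. The class $x\cup y\in H^2(\Q,\mu_2)$ is trivial at every place, since the local conditions are isotropic. So $x\cup y=dh$ for a cochain $h=h_\tau:G_\Q\to\F_2$. In (\ref{eq:CT}) for $\cE_\chi$, let $f$ be the composite of $x$ with the inclusion of $R_0$ in $R_0[\sigma_k]/(\sigma_k^2-1)$ as a subring. Then $df=\bar\chi\cup x$, and we may take $\varepsilon=\bar\chi\cup h$.

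For $v\in\Sigma$ the character $\bar\chi$ vanishes on $G_{\Q_v}$. We take $f_v=f$, and the local term is $0$. For $v\in\cP$ we have $x=dz_v$ on $G_{\Q_v}$ for a unique $z_v$, by (\ref{eq:acyclic}). We take for $f_v$ the coboundary of the image of $z_v$ in the middle term. The local term is $\inv_v(\bar\chi\cup h_v)$, where $h_v=h+z_v\cup y$ is a homomorphism $G_{\Q_v}\to\F_2$. For the remaining $v$ we take $f_v$ unramified. The local term is again $\inv_v(\bar\chi\cup h_v)$, where $h_v$ is the sum of $h$ and an unramified cochain with the same coboundary. Thus
\[
\beta(\chi)=\sum_{v\notin\Sigma}\inv_v(\bar\chi\cup h_v),
\]
and $\beta$ is a homomorphism.

Let $F$ be the compositum of $M(E[2])$ and the fields cut out by the $\psi_{i,j}$. We claim that for each $\tau$ there is a commutator $\omega_\tau$ of two elements of $G_F$ such that
\begin{equation}\label{eq:claim}
h_\tau(\omega_\tau)=1,\qquad h_{\tau'}(\omega_\tau)=0\quad(\tau'\ne\tau).
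\end{equation}
On $G_F$ the cocycles $x_\tau$ are homomorphisms, and $dh_\tau=x_\tau\cup\sigma_1x_\tau$ gives
\begin{equation}\label{eq:commutator}
h_\tau([g,g'])=b\bigl((\sigma_1+\sigma_1^{-1})x_\tau(g),\,x_\tau(g')\bigr)\qquad(g,g'\in G_F).
\end{equation}
Since $Z(E)=0$, an $\F_2$-basis of $\cL/2$ is linearly independent over $\F_4$ in $H^1(M,E[2])$. It remains so on $G_F$, because $H^1(\Gal(F/M),E[2])=0$. The image of the evaluation map
\[
s:G_F\to\Hom(\cL/2,E[2])=E[2]\otimes\Lambda_0
\]
is stable under $G_M$, hence is an $\F_4$-subspace, and so this map is surjective. As $\Psi\not\equiv0\pmod 2$, there are $g,g'\in G_F$ with $b(s(g),s(g'))=1$.

Every non-trivial element of $\cX$ ramifies at a prime that is unramified in $M(E[2])$. So there are $\sigma_{i,j}\in G_{M(E[2])}$ dual to the $\psi_{i,j}$. Let $g_\tau\in G_F$ be the iterated commutator of $g$ with $\sigma_{1,\tau_1},\dots,\sigma_{k-1,\tau_{k-1}}$. Then
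\[
x_{\tau'}(g_\tau)=\prod_{i}(\sigma_{i,\tau_i}-1)\,x_{\tau'}(g).
\]
This vanishes for $\tau'\ne\tau$, because one of the $\sigma_{i,\tau_i}$ then acts trivially. For $\tau'=\tau$ we note that $(\sigma_1+\sigma_1^{-1})\prod_{i<k}(\sigma_i-1)$ is the sum of all elements of $\Delta_0$. Hence (\ref{eq:commutator}) gives $h_\tau([g_\tau,g'])=b(s(g),s(g'))=1$. So $\omega_\tau=[g_\tau,g']$ satisfies (\ref{eq:claim}).

Let $F'/\Q$ be a finite Galois extension containing $F$ through which all the $x_\tau$ and $h_\tau$ factor. Let $d$ be the product of the primes that lie in $\Sigma$ or ramify in $F'$. Fix $\phi\in G_M$ acting non-trivially on $E[2]$. Choose primes $\ell,\ell'\in\cP$ whose Frobenius elements in $F'(\mu_{8d})$ are $\phi$ and $\phi\omega_\tau$, and use the corresponding decomposition groups above. Then $\ell\equiv\ell'\pmod{8d}$, so the character $\chi$ of $\Q(\sqrt{\ell\ell'})$ lies in $\cX$ and is locally trivial at the primes dividing $d$. Only $\ell$ and $\ell'$ contribute to $\beta_{\tau'}(\chi)$, each by the value of $h_v$ at Frobenius. The elements $\phi$ and $\phi\omega_\tau$ act in the same way on the coefficients and have the same image under $x_{\tau'}$, so the terms $z_v\cup y$ cancel. Therefore
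\[
\beta_{\tau'}(\chi)=h_{\tau'}(\phi\omega_\tau)-h_{\tau'}(\phi)=h_{\tau'}(\omega_\tau),
\]
and surjectivity follows from (\ref{eq:claim}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

By Lemma \ref{lem:Frobenius} there is a finite subgroup $X\subset\cX[2]$ on which $(\beta_\tau)_\tau$ is surjective. The proportion of $\psi_k\in X$ killed by every $\beta_\tau$ is $2^{-n^{k-1}}$.

Let $\Omega$ be the set of products $\prod_{i<k}\psi_{i,\tau_i}^{j_i}$ with $\tau\in\mathcal T$ and some $j_i=0$. It has at most $k2^kn^{k-2}$ elements. By Lemma \ref{lem:density}, the proportion of $\psi_k\in X$ such that
\begin{equation}\label{eq:faces}
\Phi(\psi\psi_k)\equiv\Phi(\psi)\pmod{2^e}\qquad\text{for all }\psi\in\Omega
\end{equation}
is at least $2^{-Drr'k2^kn^{k-2}}$. The numbers $D$, $r$, $r'$, $k$ do not depend on $n$, and we take $n>Drr'k2^k$. Then some $\psi_k$ satisfies (\ref{eq:faces}) and has $\beta_\tau(\psi_k)\ne0$ for some $\tau$. Lemma \ref{lem:key} applies to $\psi_{1,\tau_1},\dots,\psi_{k-1,\tau_{k-1}},\psi_k$ and gives (\ref{eq:goal}). \qed

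\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:Selmer}}

Let $S'$ be obtained from $S$ by adding a prime that is unramified in $M$ with Frobenius $c_\infty$, marked with the trivial character. Then $\nu_{S'}(\rho)+\dim\rho^{c_\infty}\equiv\nu_S(\rho)\pmod 2$. We take the curve of Proposition \ref{prop:initial} for $S'$ and $\epsilon=(-1)^{\nu_S(\mathbf 1)}$. After finitely many applications of Theorem \ref{thm:lower} we reach $E\in\cC(S')$ with $w(E)=\epsilon$ such that $\bigwedge^2H^1_f(M,V_2E)$ has no non-zero invariant.

The representation $H^1_f(M,V_2E)$ of $G$ is self-dual by \cite[Theorem 1.1]{Do--Do}. A constituent that is symplectic, or not self-dual, or orthogonal and repeated would therefore give an invariant in the exterior square. So $m(E,\rho)\le1$ for all irreducible $\rho$, and $m(E,\rho)=0$ unless $\rho$ is orthogonal. By P.\,Monsky \cite{Mon} we have $(-1)^{m(E,\mathbf 1)}=w(E)$. Thus $\delta(\mathbf 1)$ is even in Proposition \ref{prop:parity} for $S'$, and $m(E,\rho)\equiv\nu_S(\rho)\pmod2$ for all orthogonal irreducible $\rho$. This proves the formula.

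Admissible twists do not change $E$ over $\Q_{\ell_0}$, $\Q_{\ell_1}$ or $\Q_{\ell_2}$. For an odd prime $p$, choose $i\in\{1,2\}$ with $\ell_i\ne p$. Inertia at $\ell_i$ lies in $G_M$ and contains an element acting as $-1$ on $E[p]$. Together with $E(M)[2]=0$, this shows that $E(M)$ is torsion-free. Finally $\ell_0$ divides the denominator of $j(E)$ and can be arbitrarily large, so we obtain infinitely many $j$-invariants. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We apply Theorem \ref{thm:Selmer} to the normal closure $M$ and the marked set in (P). The trivial representation occurs once in $\C[\Hom(L,\C)]$, and $m(E,\rho)=0$ for every other constituent $\rho$. So the $2^\infty$-Selmer groups of $E$ over $\Q$ and over $L$ both have corank one. By the $2$-converse theorem (Remark \ref{rem:scope}), $\rank E(\Q)=1$. It follows that $\rank E(L)=1$ and that $\Sha(E/L)[2^\infty]$ is finite. If $P\in E(L)$, then a non-zero multiple of $P$ is rational, so $\sigma P-P$ is torsion for all $\sigma\in G$. As $E(M)$ is torsion-free, $E(L)=E(\Q)\simeq\Z$. \qed

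\section{Root numbers and examples}\label{sec:examples}

\subsection{The necessity of (P)}

For orthogonal $\rho$ let $w(E,\rho)$ be the root number of the twist of $E$ by $\rho$. The Birch and Swinnerton-Dyer conjecture for Artin twists predicts that
\begin{equation}\label{eq:parityconj}
w(E,\rho)=(-1)^{\dim(E(M)\otimes\rho)^G}.
\end{equation}
We call a function on orthogonal representations of $G$ \emph{elementary} if it has the form $\rho\mapsto(\pm1)^{\dim\rho}\det\rho(g)$, with a fixed sign and a fixed $g\in G$. Elementary functions form a group. Since
\begin{equation}\label{eq:det}
(-1)^{\dim\rho^g}=(-1)^{\dim\rho}\det\rho(g),
\end{equation}
the Chebotarev density theorem shows that each of them equals $(-1)^{\nu_S}$ for a marked set $S$ of at most two primes, which may be taken arbitrarily large.

\begin{prop}\label{prop:necessary}
Let $E$ be an elliptic curve over $\Q$ with $\rank E(\Q)=\rank E(L)=1$ which satisfies $(\ref{eq:parityconj})$ for $\rho\in\cR(L)$. Suppose that, at each prime $\ell$ with non-cyclic decomposition group in $M$, the curve $E$ is potentially multiplicative or acquires good reduction over an abelian extension of $\Q_\ell$. Then $L$ satisfies $(\mathrm P)$.
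\end{prop}
\begin{proof}
We use the local formulas of D.\,Rohrlich \cite{Ro}. At $\infty$ the local root number is $(-1)^{\dim\rho}$. If $E_{\Q_\ell}$ is the twist of a Tate curve by $\eta_\ell$, it is
\[
\det\rho_\ell(-1)\,\eta_\ell(-1)^{\dim\rho}\,(-1)^{\dim H^0(\Q_\ell,\rho\otimes\eta_\ell)},\qquad\rho_\ell=\rho|_{G_{\Q_\ell}} .
\]
If $E$ acquires good reduction over an abelian extension of $\Q_\ell$, it is $\det\rho_\ell(-1)\,w_\ell(E)^{\dim\rho}$, which is elementary. If the decomposition group is cyclic, then $\rho_\ell$ is a sum of copies of $\mathbf 1$, copies of at most one quadratic character, and pairs $\theta\oplus\theta^{-1}$. The pairs contribute $1$, so the local root number is again elementary. Hence $w(E,\rho)=(-1)^{\nu_S(\rho)}$ for a marked set $S$ independent of $\rho$, and (\ref{eq:parityconj}) gives (P).
\end{proof}

If all decomposition groups of $M$ are cyclic, every function $(-1)^{\nu_S}$ is elementary. By (\ref{eq:det}), condition (P) then says that some $g\in G$ has $\dim\rho^g$ even for all non-trivial $\rho\in\cR(L)$. Thus, granting (\ref{eq:parityconj}), this group-theoretic condition decides Poonen's question for such fields.

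\subsection{Proof of Corollary \ref{cor:main}}

In each case $S$ consists of one prime $\ell$ marked with the trivial character, so that $\nu_S(\mathbf 1)=1$.

(1) We take $\ell$ split completely in $M$, so that $\nu_S(\rho)=\dim\rho$. Let $\rho\in\cR(L)$ be non-trivial. Since $[L:\Q]$ is odd, $\rho$ has a non-zero vector fixed by a Sylow $2$-subgroup of $G$. Let $A$ be a minimal normal subgroup of $G/\ker\rho$. It is an elementary abelian $p$-group, and $\rho^A=0$. If $p=2$, then $A$ lies in every Sylow $2$-subgroup, which is a contradiction. So $p$ is odd, and the characters of $A$ in the self-dual representation $\rho$ come in pairs $\theta\ne\theta^{-1}$. Hence $\dim\rho$ is even.

(2) Here $\C[\Hom(L,\C)]=\mathbf 1\oplus\rho$ with $\rho$ irreducible, and $\nu_S(\rho)+1$ is the number of primes of $L$ above $\ell$.

(3) The set $\cR(L)$ consists of the characters of the maximal multiquadratic subfield $L_0$. For the given prime $\ell$, the non-trivial ones remain non-trivial on $G_{\Q_\ell}$. \qed

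\begin{rem}
The condition in (3) is expected to be necessary for all elliptic curves. If it fails, every place of $\Q$ has an even number of places of $L_0$ above it, with isomorphic completions. Every elliptic curve over $\Q$ then has root number $+1$ over $L_0$. By \cite{Mon}, applied to its quadratic twists, its rank over $L_0$ is even unless $\Sha(E/L_0)[2^\infty]$ is infinite.
\end{rem}

\end{document}
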